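\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dA}{d\mathrm{Area}}
\allowdisplaybreaks[4]

\begin{document}

\title[Eigenfunctions of a multichannel Schr\"odinger operator]
{The eigenfunctions of the multichannel white noise Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the law of the localised eigenfunctions of the
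Schr\"odinger operator on the line whose potential is a real, complex
or quaternionic Hermitian $N\times N$ white noise plus an arbitrary
constant matrix. An eigenfunction is distributed as
$\sqrt c\,\psi/(c+\int_{-\infty}^x|\psi|^2)$, where $\psi$ is the most
slowly growing Oseledets solution for another white noise and $\log c$
is uniformly distributed. Equivalently, deleting an eigenvalue by
double commutation gives back white noise. We obtain exact formulae
for the inverse participation ratios at every energy, and we prove the
Mirlin--Fyodorov intensity law at weak disorder for any number of
channels with arbitrary velocities.
\end{abstract}

\maketitle

\section{Introduction}

Frisch and Lloyd \cite{FL} and Halperin \cite{Hal} found that the
one-dimensional Schr\"odinger operator with white noise potential has a
density of states which can be written down at every energy. The
corresponding problem for a wire with $N$ coupled channels was solved
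only very recently. For noise in the unitary class, Fyodorov and Le
Doussal \cite{FLD} expressed the density of states and the sum of the
Lyapunov exponents through Kontsevich's matrix Airy integral
\cite{Kon}. Fyodorov \cite{Fyo} extended this to all three Dyson
classes by finding the stationary law of the Riccati matrix at complex
energy. Grabsch \cite{Gra} computed the individual Lyapunov exponents
in the unitary class from a modified Riccati matrix.

Less is known about the eigenfunctions. The distribution of their local
intensity was derived in physics in two limits: for one weakly
disordered channel \cite{AP,Kol}, and for thick wires within the sigma
model of Mirlin and Fyodorov \cite{MF,Mir}. For one channel, Rifkind
and Vir\'ag \cite{RV} proved a limit theorem for the shape at weak
disorder, and Dumaz and Labb\'e \cite{DL} described the eigenfunctions
at finite energy by joining two diffusions. For $N>1$ we are not aware
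of an exact description at finite energy and disorder. One difficulty
is that an eigenfunction selects a single direction among the $N$
decaying solutions on each side, and this direction depends on the
potential on both sides.

This paper gives such a description (Theorem~\ref{thm:main}). It holds
for every $N$, in all three classes, at every energy and for an
arbitrary transverse Hamiltonian. The eigenfunction is an explicit
function of the one solution $\psi$ which grows along the whole line at
the smallest positive Lyapunov exponent $\gamma_N$. As a consequence,
the mean inverse participation ratio is
\[
P_2=\frac16\,\frac{\EE y^2}{\EE y}\;,\qquad
y=\frac{|\psi(0)|^2}{\int_{-\infty}^0|\psi|^2}\;,
\]
and the law of $y$ is given by a finite-dimensional integral. For $N=1$
this reduces to $P_2=\gamma/3-\gamma'/(6\gamma)$, where $\gamma(E)$ is
the Lyapunov exponent.

Our main tool is the double commutation method of Gelfand and Levitan
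\cite{Dei,GT}. We show that it preserves matrix white noise when its
initial data are drawn from suitable measures $\nu_k$. This is a
statement of the same type as the Brownian analogues of Burke's theorem
\cite{MY,OY,RVa} and the invariance of white noise under KdV
\cite{KMV}. The $\nu_k$ should be viewed as real-energy relatives of
the stationary laws in \cite{Fyo,Gra}. They yield formulae for the
density of states and the Lyapunov exponents, which we do not claim as
new in the cases treated in \cite{FLD,Fyo,Gra}. Our proofs do not use
those papers.

\section{Solutions and their commutation}

Let $\F=\R,\mathbb C$ or $\mathbb H$ and $\beta=\dim_\R\F$. Scalars act
on vectors from the right, and $\Tr$ is the real part of the trace. Let
$\cH$ be the space of Hermitian $N\times N$-matrices over $\F$ with the
scalar product $\langle X,Y\rangle=\Tr XY$. Lebesgue measure and the
area of hypersurfaces in $\cH$ refer to this scalar product.

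A \emph{standard noise} is a Brownian motion $W$ in $\cH$, on the line
or on a half-line, with $W(0)=0$ and
$\EE\langle W(x),X\rangle^2=2|x|\langle X,X\rangle$. Other strengths of
disorder follow by scaling. For a fixed $A\in\cH$ we study
\[
H=-\frac{d^2}{dx^2}+A+W'(x)\qquad\text{on } L^2(\R,\F^N)\;.
\]
Additive constants in $W$ are irrelevant and will be dropped. With
$A_E=A-E$, the equation $H\psi=E\psi$ means that $\psi\in C^1$ and
\begin{equation}\label{eq:schr}
d\psi'=(A_E\,dx+dW)\,\psi\;.
\end{equation}
For any continuous $W$ this is a linear ordinary differential equation
with continuous coefficients for $(\psi,\psi'-W\psi)$. The Wronskian
$[\psi,\eta]=\psi^*\eta'-\psi'^*\eta$ of two solutions is constant. The
following facts are obtained by standard methods in
Appendix~\ref{appA}.

\begin{lemma}\label{lem:basic}
Almost surely $H$ is self-adjoint with pure point spectrum. For every
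$E\in\R$ there are numbers $\gamma_1>\dots>\gamma_N>0$ such that almost
surely \eqref{eq:schr} has a basis of solutions
$\psi_{\pm1},\dots,\psi_{\pm N}$, unique up to scalars, with
\[
\lim_{|x|\to\infty}\frac1x\log\big(|\psi_{\pm j}(x)|+|\psi_{\pm j}'(x)|\big)
=\pm\gamma_j\;.
\]
The solutions which are square integrable at $+\infty$ are spanned by
the $\psi_{-j}$, and those square integrable at $-\infty$ by the
$\psi_{+j}$.
\end{lemma}

Comparison of growth rates gives $[\psi_i,\psi_j]=0$ unless $i+j=0$. We
write $\cU_k$ for the span of $\psi_{-1},\dots,\psi_{-k}$. It consists
of the solutions which decay at $+\infty$ at rate at least $\gamma_k$.
The \emph{slowest solution} $\psi:=\psi_N$ is thus characterised, up to
a scalar, by
\begin{equation}\label{eq:slowest}
\psi\in L^2(\R_-)\;,\qquad [\psi,\eta]=0\quad\text{for all }\eta\in\cU_{N-1}\;.
\end{equation}
We put
\[
m(x)=\int_{-\infty}^x|\psi|^2\;,\qquad y=\frac{|\psi(0)|^2}{m(0)}\;.
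\]
The process $m'/m$ is stationary and ergodic, and
$(|\psi|^2+|\psi'|^2)/m$ is stationary and positive. The ergodic
theorem therefore gives
\begin{equation}\label{eq:Ey}
\EE y=\lim_{|x|\to\infty}\frac1x\log m(x)=2\gamma_N\;.
\end{equation}

We recall double commutation \cite{Dei,GT} in the form needed below.

\begin{lemma}\label{lem:comm}
Let $\Psi$ be an $N\times k$-matrix of solutions of \eqref{eq:schr}
with $\Psi^*\Psi'$ Hermitian. Let $M(x)$ be Hermitian and invertible
with $M'=\Psi^*\Psi$, and put $Y=\Psi M^{-1}\Psi^*$.
\begin{enumerate}
\item[(a)] $\Phi=\Psi M^{-1}$ solves \eqref{eq:schr} with $W-2Y$ in
place of $W$. Moreover $\Phi^*\Phi'$ is Hermitian and
$(-M^{-1})'=\Phi^*\Phi$.
\item[(b)] Let $M>0$. Split off the last column,
$\Psi=(\Psi_\circ,\eta)$ and
$M=\big(\begin{smallmatrix}M_\circ&\mu\\ \mu^*&*\end{smallmatrix}\big)$,
and put $Y_\circ=\Psi_\circ M_\circ^{-1}\Psi_\circ^*$,
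$\hat\eta=\eta-\Psi_\circ M_\circ^{-1}\mu$ and
$\hat m=1/(M^{-1})_{kk}$. Then $\hat\eta$ solves \eqref{eq:schr} for
$W-2Y_\circ$, and
\[
Y=Y_\circ+\hat\eta\hat\eta^*/\hat m\;,\qquad \hat m'=|\hat\eta|^2\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\Phi'=\Psi'M^{-1}-Y\Phi$. Since $\Psi^*\Psi'=\Psi'^*\Psi$,
the matrix $\Phi^*\Phi'$ is Hermitian and
$\Psi'M^{-1}\Psi^*\Phi+Y\Phi'=Y'\Phi$. A second differentiation gives
$d\Phi'=(A_E\,dx+dW-2Y'dx)\Phi$.

(b) Block inversion of $M$ gives the formula for $Y$ and shows that
$\hat\eta/\hat m$ is the last column of $\Phi$. By (a),
$(-1/\hat m)'=|\hat\eta/\hat m|^2$. Now apply (a) to this column, with
$-1/\hat m$ in place of $M$. It follows that $\hat\eta$ is a solution
for $W-2Y+2\hat\eta\hat\eta^*/\hat m=W-2Y_\circ$.
\end{proof}

\section{The law of the eigenfunctions}

Let $(E_n,\varphi_n)$ run through the eigenvalues of $H$ and an
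orthonormal basis of eigenfunctions. The integrated density of states
is
\[
\cN(E)=\EE\sum_{E_n\le E}|\varphi_n(0)|^2\;.
\]
Given an energy $E$, its slowest solution $\psi$ and a number $c>0$, we
define
\begin{equation}\label{eq:insert}
\varphi^c=\frac{\sqrt c\;\psi}{c+m}\;,\qquad
W^c=W-\frac{2\psi\psi^*}{c+m}\;.
\end{equation}
By Lemma~\ref{lem:comm}(a) and \eqref{eq:Ey}, $\varphi^c$ is a
normalised eigenfunction with eigenvalue $E$ for the potential $W^c$.
We show that all eigenfunctions arise in this way. To state the result
we need the integrals $I_0=1$ and
\begin{equation}\label{eq:Ik}
I_k(E)=\!\!\int\limits_{y_1>\dots>y_k>0}\!\!\!\! dy\int dU\;
e^{\Tr(A_EY-Y^3/12)}\prod_{j=1}^k y_j^{\frac{\beta(N-k)-1}{2}}
\prod_{j<l\le k}\frac{(y_j-y_l)^\beta}{(y_j+y_l)^{\beta/2}}\;,
\end{equation}
where $Y=U\,\mathrm{diag}(y_1,\dots,y_k,0,\dots,0)\,U^*$ and $dU$ is
the normalised Haar measure of the unitary group of $\F^N$.

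\begin{theorem}\label{thm:main}
Almost surely all eigenvalues of $H$ are simple over $\F$. For every
Borel function $F(E,W,\varphi)\ge0$ which is invariant under
multiplication of $\varphi$ by unit scalars,
\begin{equation}\label{eq:main}
\EE\sum_nF(E_n,W,\varphi_n)
=\int_\R dE\;\cN(E)\int_0^\infty\frac{dc}{c}\;\EE\,F(E,W^c,\varphi^c)\;.
\end{equation}
Moreover,
\begin{equation}\label{eq:IDS}
\cN=\frac{I_{N-1}}{\sqrt\pi\,I_N}\;,\qquad \frac{d\cN}{dE}=2\gamma_N\,\cN\;.
\end{equation}
\end{theorem}

The right hand side of \eqref{eq:main} does not depend on the
normalisation of $\psi$, because $dc/c$ is scale invariant. The
parameter $c$ fixes the position of the eigenfunction: half of its mass
lies to the left of the point where $m=c$. The inverse of
\eqref{eq:insert} is
\[
W=W^c+\frac{2\varphi^c(\varphi^c)^*}{\int_x^\infty|\varphi^c|^2}\;.
\]
Hence \eqref{eq:main} says that deleting an eigenvalue of $H$ by double
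commutation leaves white noise, as deleting a point of a Poisson process
leaves a Poisson process.

\section{Proof of Theorem~\ref{thm:main}}

We construct white noise on a half-line together with its $k$ fastest
decaying solutions. The left hand side of \eqref{eq:main} is then
described by $k=N$ on both half-lines, and the right hand side by $k=N$
on the left and $k=N-1$ on the right. A change of variables in finite
dimension identifies the two descriptions.

Fix $E$. For $1\le k\le N$ let $\cF_k$ be the set of pairs $u=(q,p)$ of
$N\times k$-matrices such that $q^*p$ is Hermitian and $\binom qp$ has
rank $k$. At such pairs $u\mapsto q^*p-p^*q$ is a submersion to the
anti-Hermitian matrices. So $\cF_k$ is a manifold with the smooth
measure $du=\delta(q^*p-p^*q)\,dq\,dp$. We put $Y=qq^*$ and
\[
\cE(u)=\Tr\Big(p^*p+\frac{Y^3}{12}-A_EY\Big)\;,
\]
and we let $\nu_k$ be the probability measure proportional to
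$e^{-\cE}du$. Its normalisability is shown in Lemma~\ref{lem:coord}.

Given $u\in\cF_k$ and a continuous $W$ on $\R_+$, let $\Psi$ solve
\eqref{eq:schr} with $\Psi(0)=q$ and $\Psi'(0)=p+\frac12Yq$. Apply
Lemma~\ref{lem:comm} with $M=1+\int_0^x\Psi^*\Psi$. This gives functions
$Y(x)$ and $\Phi(x)$, with $Y(0)=qq^*$, and a new potential
\[
\mathsf D_uW=W-2Y(\cdot)\;.
\]
For $k=0$ we let $\mathsf D$ be the identity.

For almost every $u$ the matrix $q$ has rank $k$. There is then an
$X\in\cH$ with $Xq=p-\frac12Yq$, unique up to matrices which annihilate
$q$. We write $[X]$ for its class. The transformation $\mathsf D_u$
depends only on $([X],Y)$, and
\begin{gather}
\Psi'(0)=(X+Y)q\;,\qquad \Phi(0)=q\;,\qquad\Phi'(0)=Xq\;,\nonumber\\
\cE=\Tr\Big(Y\big(X+\tfrac12Y\big)^2+\frac{Y^3}{12}-A_EY\Big)=S(X+Y)-S(X)\;,
\label{eq:S}
\end{gather}
where $S(X)=\Tr(\frac13X^3-A_EX)$.

\begin{lemma}\label{lem:coord}
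The integral $\int e^{-\cE}du$ equals $I_k$ up to a factor independent
of $E$. In the variables $([X],Y)$ one has
\[
\nu_N=\cZ_N^{-1}e^{-\cE}\,dX\,dY\;,\qquad
\nu_{N-1}=\cZ_{N-1}^{-1}e^{-\cE}\,d[X]\,\dA(Y)\;,
\]
where $Y$ runs through the positive definite cone and its boundary,
respectively. The normalisations satisfy
$\cZ_{N-1}/\cZ_N=I_{N-1}/(\sqrt\pi I_N)$.
\end{lemma}

\begin{proof}
The singular value decomposition of $q$ maps $dq$ to a constant times
$\prod y_j^{\beta(N-k+1)/2-1}\prod_{j<l}(y_j-y_l)^\beta dy\,dU$. Let $q$
be diagonal with entries $\sqrt{y_j}$, so that $p_{jl}=X_{jl}\sqrt{y_l}$
up to a translation. In $\delta(q^*p-p^*q)\,dp$, each of the last $N-k$
rows contributes $\prod_l y_l^{\beta/2}$. A diagonal entry contributes
$y_j^{1/2}y_j^{-(\beta-1)/2}$, and a pair $p_{jl},p_{lj}$ with
$j<l\le k$ contributes a constant. The image of $du$ is therefore
proportional to
\[
\prod_{j\le k} y_j^{\beta(N-k)}\prod_{j<l\le k}(y_j-y_l)^\beta\;dy\,dU\,d[X]\;.
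\]
By Weyl's integration formula this is proportional to $dY\,dX$ for $k=N$
and to $\dA(Y)\,d[X]$ for $k=N-1$, with the same constant.

By \eqref{eq:S}, $X+\frac12Y$ is Gaussian given $Y$, with the covariance
of the Kontsevich model \cite{Kon}. The quadratic form has the
eigenvalues $y_j$, and $\frac12(y_j+y_l)$ with multiplicity $\beta$ for
$j\le k$, $j<l\le N$, where $y_l=0$ for $l>k$. Integration over $[X]$
gives \eqref{eq:Ik}, which converges because $y_j-y_l\le y_j+y_l$. For
$k=N$ there is one more Gaussian variable than for $k=N-1$, which
accounts for $\sqrt\pi$.
\end{proof}

\begin{proposition}\label{prop:burke}
Let $u$ have law $\nu_k$ and be independent of a standard noise $W$ on
$\R_+$. Then $\hat W=\mathsf D_uW$ is a standard noise. The columns of
$\Phi$ form an orthonormal basis, in $L^2(\R_+)$, of the space $\cU_k$
of $\hat W$. Moreover,
\begin{equation}\label{eq:gamma}
2(\gamma_1+\dots+\gamma_k)=\int\Tr Y\,d\nu_k=-\partial_E\log I_k\;.
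\end{equation}
\end{proposition}

\begin{proof}
Let $g(0)=1$ and $g'=-\frac12gg^*\Psi^*\Psi g$. Then $gg^*=M^{-1}$, so
that $g$ exists for all $x\ge0$. Put $q(x)=\Psi g$ and $p(x)=q'(x)$.
Then $Y(x)=qq^*$, $Y'=pq^*+qp^*$ and $\Psi'g=p+\frac12Yq$. Hence
$u(x)=(q,p)$ stays in $\cF_k$ and starts at $u$. Using $q^*p=p^*q$ one
finds
\begin{equation}\label{eq:forward}
dq=p\,dx\;,\qquad dp=\big(A_E-\tfrac14Y^2-Y'\big)q\,dx+dW\,q\;.
\end{equation}
In terms of $\hat W$, the same path solves
\begin{equation}\label{eq:backward}
dq=p\,dx\;,\qquad dp=\big(A_E-\tfrac14Y^2+Y'\big)q\,dx+d\hat W\,q\;.
\end{equation}
Both are ordinary differential equations for $q$ and $p-Wq$,
respectively $p-\hat Wq$. We have just solved \eqref{eq:forward} for all
positive times, from any initial point and for any continuous $W$. The
substitution $x\mapsto L-x$, $p\mapsto-p$ turns \eqref{eq:backward} into
an equation of the form \eqref{eq:forward}. For every $\hat W$, the map
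$u(0)\mapsto u(L)$ defined by \eqref{eq:backward} is therefore a
diffeomorphism from its domain of existence \emph{onto} $\cF_k$.

We compute its Jacobian. Let $(e_\alpha)$ be an orthonormal basis of
$\cH$ and $\Delta=2\sum_\alpha\Tr(q^*e_\alpha^2q)$. On the space of all
pairs $(q,p)$, equation \eqref{eq:backward} conserves $q^*p-p^*q$. Its
only term with non-zero divergence is
$Y'q=2\sum_\alpha e_\alpha q\,\Tr(p^*e_\alpha q)$, and this divergence
is $\Delta$. The Jacobian with respect to $du$ is thus
$\exp\int_0^L\Delta\,dx$.

Now fix $u(0)$. Since $d\hat W=dW-2Y'dx$, Girsanov's theorem shows that
the law of $\hat W|_{[0,L]}$ has the density
\[
\exp\Big(-\int_0^L\langle Y',d\hat W\rangle-\int_0^L\langle Y',Y'\rangle\,dx\Big)
\]
with respect to the law of a standard noise, on the event that
\eqref{eq:backward} has a solution up to $L$. It has no mass outside
this event. To justify this, stop at the exit from compact subsets of
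$\cF_k$ and use that \eqref{eq:forward} does not explode. If
\eqref{eq:backward} is driven by a standard noise, It\^o's formula gives
\[
d\cE=\langle Y',Y'\rangle\,dx+\langle Y',d\hat W\rangle+\Delta\,dx\;.
\]
The density is therefore
$\exp\big(\cE(u(0))-\cE(u(L))+\int_0^L\Delta\,dx\big)$. Multiply it by
$e^{-\cE(u(0))}du(0)$ and change variables to $u(L)$ at fixed $\hat W$.
The result is $e^{-\cE(u(L))}du(L)$. Thus $\hat W|_{[0,L]}$ is a
standard noise, $u(L)$ has law $\nu_k$, and $u(\cdot)$ is stationary.

It remains to identify $\Phi$. The Wronskian pairing of the columns of
$\Psi$ with the space $\cU_k$ of $W$ is almost surely non-degenerate.
Indeed, degeneracy is a proper analytic condition on the connected
manifold of isotropic $k$-planes, and $u$ has a density and is
independent of $W$. So the span of $\Psi$ is complementary to the
solutions which grow more slowly than $\psi_k$. The singular values of
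$\binom{\Psi}{\Psi'}(x)$ then have the exponential rates
$\gamma_1,\dots,\gamma_k$. We have
\[
\binom{\Psi}{\Psi'}=\binom{q}{p+\frac12Yq}g^{-1}\;,\qquad
\binom{\Phi}{\Phi'}=\binom{q}{p-\frac12Yq}g^*\;,
\]
where the first factors are stationary and of rank $k$. The singular
values of $g^{-1}=g^*M$ therefore have the same rates, in probability.
Since $(\Tr\log M)'=\Tr Y$, the ergodic theorem gives \eqref{eq:gamma}.
Also $\|g\|=e^{-\gamma_kx+o(x)}$ in probability, so the $k$ columns of
$\Phi$ lie in the space $\cU_k$ of $\hat W$ and span it. Finally,
$\int_0^x\Phi^*\Phi=1-M(x)^{-1}\to1$.
\end{proof}

We treat the negative half-line through the reflection
$W(x)\mapsto-W(-x)$, which preserves the standard noise. Let
$\tilde W_L,\tilde W_R$ be independent standard noises on $\R_+$. For
data $(X_L,Y_L,X_R,Y_R)$ with $Y_L,Y_R>0$, let $W$ be the potential
whose two halves are the transforms of $\tilde W_L$ and $\tilde W_R$ by
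$(X_L,Y_L)$ and $(X_R,Y_R)$. If the data have law $\nu_N\otimes\nu_N$,
then $W$ is a standard noise by Proposition~\ref{prop:burke}, and $X_L$,
$X_R$ are the outward logarithmic derivatives at $0$ of its decaying
solutions. These solutions join to an eigenfunction $\varphi$ of
$H+s\delta_0$ with eigenvalue $E$ precisely when $s$ is an eigenvalue of
\[
D=X_L+X_R\;,
\]
with eigenvector $\varphi(0)$. Restrict $D$ to the hypersurface of
matrices with simple eigenvalue $s$, and let $\mathbf R_{E,s}$ be the
product of the law of $(\tilde W_L,\tilde W_R)$ with the measure
\begin{equation}\label{eq:R}
\cZ_N^{-2}\,e^{S(X_L)+S(X_R)-S(X_L+Y_L)-S(X_R+Y_R)}\;dX_L\,\dA(D)\,dY_L\,dY_R\;.
\end{equation}
The next statement is a formula of Kac--Rice type. We prove it in
Appendix~\ref{appB}.

\begin{proposition}\label{prop:KR}
Almost surely all eigenvalues of $H$ are simple and all
$\varphi_n(0)\ne0$. For Borel functions $F\ge0$,
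\[
\EE\sum_n|\varphi_n(0)|^2F(E_n,W)=\int_\R dE\;\mathbf R_{E,0}\big[F(E,W)\big]\;.
\]
\end{proposition}

\begin{lemma}\label{lem:change}
For every $E$ and every Borel function $F\ge0$,
\[
\int_0^\infty\frac{dc}c\;\EE\big[|\varphi^c(0)|^2F(W^c)\big]
=\frac{\cZ_N}{\cZ_{N-1}}\;\mathbf R_{E,0}\big[F(W)\big]\;.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:burke} we may build the standard noise $W$ on
the left hand side from $\tilde W_L$ with data $(X_1,Y_1)$ of law
$\nu_N$, and from $\tilde W_R$ with independent data $([X_2],Y_2)$ of
law $\nu_{N-1}$. Let the unit vector $n$ span the kernel of $Y_2$, so
that $X_2$ is defined modulo $\R nn^*$.

\emph{The slowest solution.} Almost surely the compression of $X_1+X_2$
to $n^\perp$ is invertible. There is then exactly one representative
$X_2$ for which $D=X_1+X_2$ is singular. The kernel of $D$ is spanned by
a unit vector $v$ with $n^*v\ne0$. Put $P=vv^*$. The solution with
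\[
\psi(0)=v\;,\qquad\psi'(0)=X_2v=-X_1v
\]
satisfies \eqref{eq:slowest}, so it is the slowest solution. On the
reflected left half-line it equals $\Phi a$, where $a=q_1^{-1}v$ and
$Y_1=q_1q_1^*$. By Lemma~\ref{lem:comm}(a) we have $m=a^*M^{-1}a$ there.
In particular
\begin{equation}\label{eq:y}
y=\frac1{m(0)}=\frac{1}{v^*Y_1^{-1}v}\;.
\end{equation}
We replace $c$ by $b=1/(c+m(0))\in(0,y)$. Then
$|\varphi^c(0)|^2\,dc/c=|db|$.

\emph{The new potential.} We claim that $W^c$ is built from the same
noises $\tilde W_L,\tilde W_R$ with the data
\begin{equation}\label{eq:new}
(X_L,Y_L)=(X_1+bP,\;Y_1-bP)\;,\qquad (X_R,Y_R)=(X_2-bP,\;Y_2+bP)\;.
\end{equation}
On the left, $X_L+Y_L=X_1+Y_1$. So the new data replace $\Psi$ by
$\Psi C$, where $CC^*=1-baa^*=(1+aa^*/c)^{-1}$. Consequently
\[
Y_L(x)=\Psi\big(M+aa^*/c\big)^{-1}\Psi^*=Y_1(x)-\frac{\psi\psi^*}{c+m}\;.
\]
The reflection changes the sign of $W$, so this is the claim on $\R_-$.
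On the right, the new data add to $\Psi$ a column $\eta$ with
$\eta(0)=\sqrt b\,v$ and $\eta'(0)=\sqrt b\,(X_2+Y_2)v$. In
Lemma~\ref{lem:comm}(b) we get $\hat\eta(0)=\sqrt b\,v$,
$\hat\eta'(0)=\sqrt b\,X_2v$ and $\hat m(0)=1$. Hence
$\hat\eta=\sqrt b\,\psi$ and $\hat m=b(c+m)$. This gives
$Y_R(x)=Y_2(x)+\psi\psi^*/(c+m)$, which is the claim on $\R_+$.

\emph{The measure.} We have to transform
\[
(\cZ_N\cZ_{N-1})^{-1}\,e^{S(X_1)+S(X_2)-S(X_1+Y_1)-S(X_2+Y_2)}\;
dX_1\,dY_1\,d[X_2]\,\dA(Y_2)\,db\;.
\]
The hypersurface of singular matrices has the unit normal $P$ at $D$ and
the unit normal $nn^*$ at $Y_2$. Projecting it along $nn^*$ gives
$d[X_2]=|n^*v|^2\,\dA(D)$. Now fix $D$. Every positive definite $Y_R$ is
uniquely of the form $Y_2+bP$ with $Y_2\ge0$ singular and $b>0$, and
\begin{equation}\label{eq:cone}
dY_R=|n^*v|^2\,\dA(Y_2)\,db\;.
\end{equation}
Finally, at fixed $(D,Y_R)$, the map $(X_1,Y_1)\mapsto(X_L,Y_L)$ is a
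translation. By \eqref{eq:y} it turns the conditions $Y_1>0$, $b<y$ into
$Y_L>0$. The volume element is thus the one in \eqref{eq:R}, and
$X_L+X_R=D$.

In the exponent, $X_1+Y_1$ and $X_2+Y_2$ are unchanged by
\eqref{eq:new}. Further,
\[
S(X\pm bP)-S(X)=\pm b\big(|Xv|^2-v^*A_Ev\big)+b^2\,v^*Xv\pm\frac{b^3}3\;.
\]
Since $X_2v=-X_1v$, we obtain $S(X_L)+S(X_R)=S(X_1)+S(X_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\kappa=\cZ_{N-1}/\cZ_N$. At a simple eigenvalue, $\varphi$ is
determined by $(E,W)$ up to a unit scalar. We may therefore apply
Proposition~\ref{prop:KR} and Lemma~\ref{lem:change} to the function
$F/|\varphi(0)|^2$. This gives \eqref{eq:main} with $\kappa$ in place of
$\cN$.

Take $F=|\varphi(0)|^2\,1_{\{E\le E_0\}}$. Since
$\int|\varphi^c(0)|^2dc/c=y$, equation \eqref{eq:Ey} gives
\[
\cN(E_0)=\int_{-\infty}^{E_0}2\gamma_N\,\kappa\;dE\;.
\]
By Lemma~\ref{lem:coord} and \eqref{eq:gamma} we have
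$\kappa'=2\gamma_N\kappa$. Laplace's method in \eqref{eq:Ik} shows that
$\log I_k\sim\frac43k|E|^{3/2}$ for $E\to-\infty$, so that
$\kappa(-\infty)=0$. Hence $\cN=\kappa$, which proves \eqref{eq:main}
and \eqref{eq:IDS}.
\end{proof}

\section{The inverse participation ratios}

Let $t(x)=\int_{-\infty}^x|\varphi|^2$ be the distribution function of
the mass of an eigenfunction. For $\varphi^c$ it equals $m/(c+m)$. Thus
$\log\frac{t}{1-t}=\log m-\log c$ is a primitive of the stationary
process $m'/m$.

\begin{corollary}
Almost surely every eigenfunction satisfies
\[
\lim_{x\to-\infty}\frac{\log t(x)}{|x|}
=\lim_{x\to+\infty}\frac{\log(1-t(x))}{x}=-2\gamma_N(E_n)\;.
\]
For every $\lambda>0$, the measure $\EE\sum_n\delta_{(E_n,\varphi_n)}$,
with $\varphi_n$ taken modulo unit scalars, is invariant under
\[
\varphi\mapsto\frac{\sqrt\lambda\;\varphi}{\lambda(1-t)+t}\;.
\]
\end{corollary}

\begin{proof}
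The first claim follows from \eqref{eq:main} and \eqref{eq:Ey}. The map
in the second claim sends $\varphi^c$ to $\varphi^{\lambda c}$.
\end{proof}

Let $\mathbb Q_E$ be the law of an eigenfunction of energy $E$, seen
from a point drawn from its own density. It is defined by
\[
\EE\sum_n|\varphi_n(0)|^2F(E_n,\varphi_n)=\int\mathbb Q_E[F]\;d\cN(E)\;.
\]
For $\tau=t(0)$ we have $|\varphi^c(0)|^2dc/c=y\,|d\tau|$. So
Theorem~\ref{thm:main} provides, for every $E$, the version
\begin{equation}\label{eq:Q}
\mathbb Q_E[F]=\frac1{2\gamma_N}\,\EE\Big[y\int_0^1F(E,\varphi^c)\,d\tau\Big]\;,
\qquad c=m(0)\,\frac{1-\tau}{\tau}\;.
\end{equation}
The mean inverse participation ratios are
$P_j=\mathbb Q_E\big[\int|\varphi|^{2j}\big]$. By translation invariance
they equal $\mathbb Q_E\big[|\varphi(0)|^{2j-2}\big]$.

\begin{proposition}\label{prop:IPR}
For every $E$ and every real $j\ge1$,
\begin{equation}\label{eq:IPR}
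P_j=\frac{\Gamma(j)^2}{\Gamma(2j)}\;\frac{1}{2\gamma_N}
\int\frac{d\nu_N(X_1,Y_1)\;d\nu_{N-1}([X_2],Y_2)}{(v^*Y_1^{-1}v)^j}\;,
\end{equation}
where the unit vector $v$ spans the kernel of $Y_2(X_1+X_2)$. In
particular $P_2\ge\gamma_N/3$. For $N=1$ and integer $j$,
\[
P_j=(-1)^{j-1}\frac{(j-1)!^2}{(2j-1)!}\,\frac{\partial_E^j\cZ_1}{\partial_E\cZ_1}\;,
\qquad \cZ_1=\pi^2\big(\mathrm{Ai}^2+\mathrm{Bi}^2\big)(A-E)\;,
\]
and $P_2=\gamma_1/3-\gamma_1'/(6\gamma_1)$.
\end{proposition}

\begin{proof}
We have $|\varphi^c(0)|^2=y\,\tau(1-\tau)$. By \eqref{eq:Q},
$P_j=\frac{\Gamma(j)^2}{\Gamma(2j)}\,\EE y^j/(2\gamma_N)$, and
\eqref{eq:y} gives \eqref{eq:IPR}. The inequality is
$\EE y^2\ge(\EE y)^2$. For $N=1$ we have $y=Y_1$ and
\[
\cZ_1=\sqrt\pi\int_0^\infty y^{-1/2}e^{A_Ey-y^3/12}\,dy\;,
\]
which is the classical integral for
$\pi^2(\mathrm{Ai}^2+\mathrm{Bi}^2)$. Hence
$\EE y^j=(-\partial_E)^j\cZ_1/\cZ_1$, and
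$\EE y^2=4\gamma_1^2-2\gamma_1'$.
\end{proof}

\section{The weak-disorder limit}

Weak disorder corresponds by scaling to $E\to\infty$. We allow $A$ to
depend on $E$, so that the channels keep different velocities in the
limit. The local envelope of an eigenfunction is measured by its energy
density
\[
\epsilon=|\varphi'(0)|^2+\varphi(0)^*(E-A)\varphi(0)\;.
\]

\begin{proposition}
Let $E\to\infty$ and $(E-A)/E\to K>0$. Then the law of $\epsilon$ under
$\mathbb Q_E$ converges to the law of $\zeta\,\tau(1-\tau)$. Here $\tau$
is uniform on $(0,1)$, and $\zeta$ is independent of $\tau$ with density
$\zeta e^{-\zeta}$ on $\R_+$.
\end{proposition}

The limit has the moments $j!\,(j-1)!^2/(2j-1)!$ of order $j-1$. It is
the envelope law found in \cite{AP,Kol} for one channel and in
\cite{MF,Mir} for thick wires. In particular it does not depend on $N$,
$\beta$ or $K$.

\begin{proof}
We use the notation of Lemma~\ref{lem:change} and put
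$\bar X=X_1/\sqrt E$, $\bar Y=EY_1$ and $\bar y=Ey$. By \eqref{eq:S},
the density of $(\bar X,\bar Y)$ converges pointwise to a multiple of
$e^{-\Tr\bar Y(\bar X^2+K)}$. Dominated convergence after integration
over $\bar X$ shows that the normalisation converges and that
$\Tr\bar Y$ has bounded second moment. So the law converges in total
variation, and $\bar y\le\Tr\bar Y$ is uniformly integrable. Up to an
error $o(1)$ we may therefore replace the law of $(\bar X,\bar Y)$ by
its limit.

The vector $v$ is a function of $\bar X$ and of independent data. Given
these, \eqref{eq:y} and \eqref{eq:cone} show that under the limit law
$\bar y$ is exponential with mean $\theta=1/v^*(\bar X^2+K)v$. Thus
$\zeta=\bar y/\theta$ is a standard exponential variable independent of
$\theta$, and $\EE\theta\ge\EE(\|\bar X\|^2+\|K\|)^{-1}>0$. The weight
$y$ in \eqref{eq:Q} is proportional to $\theta\zeta$. It changes the
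density of $\zeta$ to $\zeta e^{-\zeta}$. Finally,
$(\varphi^c)'(0)=-\sqrt c\,b\,(X_1v+bv)$ with $b<y=\bar y/E$, so that
\[
\epsilon=y\,\tau(1-\tau)\big(|X_1v+bv|^2+v^*(E-A)v\big)
=\zeta\,\tau(1-\tau)+o(1)
\]
in probability.
\end{proof}

\section{Outlook}

Theorem~\ref{thm:main} reduces every question about a single
eigenfunction to a question about one Oseledets solution at fixed
energy. For $N>1$ we have not expressed the integral \eqref{eq:IPR}
through the $I_k$, and we do not know whether this is possible. It is
also natural to iterate \eqref{eq:main}. Inserting two eigenvalues
should describe pairs of eigenfunctions, and with them level
correlations and the conductivity.

The invariance of the noise under the full unitary group is essential in
Proposition~\ref{prop:burke}: it makes the friction in
\eqref{eq:forward} match the covariance of the noise. Our results
therefore do not cover the Anderson model on a strip, whose disorder is
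diagonal.

\appendix

\section{Lyapunov exponents and point spectrum}\label{appA}

We prove Lemma~\ref{lem:basic}. The transfer matrices $T(x)$ of
\eqref{eq:schr} form a cocycle over the ergodic shift of $W$, and
$\sup_{0\le x\le1}\log\|T(x)^{\pm1}\|$ is integrable. They lie in the
semisimple group $G$ generated by the matrices
$\big(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\big)$ and
$\big(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\big)$ with $X\in\cH$.
Its restricted root system is of type $C_N$.

We use the following theorem \cite{GR,GM}, see also \cite[Ch.~10]{BQ}.
If independent, identically distributed elements of a connected
semisimple real linear group have a first moment, and their support
generates a Zariski dense subgroup, then their Lyapunov vector lies in
the open Weyl chamber. For $G$ this means $\gamma_1>\dots>\gamma_N>0$.

To check Zariski density, put
$\mathsf a=\big(\begin{smallmatrix}0&1\\A_E&0\end{smallmatrix}\big)$ and
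$\mathsf n_X=\big(\begin{smallmatrix}0&0\\X&0\end{smallmatrix}\big)$.
Approximating step functions by continuous $W$ shows that the support of
$T(1)$ contains $e^{(1-x)\mathsf a}e^{\mathsf n_X}e^{x\mathsf a}$ for
all $X\in\cH$ and $0\le x\le1$. The Lie algebra of the Zariski closure
therefore contains $\mathsf n_X$ and
\[
[\mathsf a,[\mathsf a,\mathsf n_X]]
=\begin{pmatrix}0&-2X\\A_EX+XA_E&0\end{pmatrix}\;.
\]
These generate the Lie algebra of $G$. The two-sided Oseledets theorem
now gives the basis $\psi_{\pm j}$.

Almost surely there are unit intervals $J$, tending to $+\infty$ and to
$-\infty$, on which $W$ oscillates by at most $1$. On them the
differential equation gives
\[
\sup_J\big(|f|+|f'|\big)\le C\big(\|f\|_{L^2(J)}+\|Hf\|_{L^2(J)}\big)
\]
with a uniform constant. So the Wronskian of two elements of the maximal
domain of $H$ tends to zero along these intervals, and $H$ is
self-adjoint on that domain. The same bound shows that a square
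integrable solution cannot grow exponentially.

For the point spectrum we follow Simon and Wolff \cite{SW}. Let $h$ be
the indicator function of $[-l,l]$. Write
\begin{equation}\label{eq:sigma}
W=W_\sigma=W^\perp+\sigma\int_0^xh\;,
\end{equation}
where $\sigma$ is a real Gaussian variable with density $\varrho$,
independent of $W^\perp$. Then $H=H_\sigma=H_0+\sigma h$. Let
$\mathcal B$ be the set of energies at which the square integrable
solutions on one of the two half-lines do not form a space of dimension
$N$. It does not depend on $\sigma$, and by Fubini's theorem it is
almost surely a Lebesgue null set.

Let $f=hf\in L^2$ have the spectral measure $\mu_\sigma$ for $H_\sigma$.
If $E\notin\mathcal B$ is not an eigenvalue, variation of constants
shows that $f$ is in the range of $H_\sigma-E$. Then
$\int(E'-E)^{-2}d\mu_\sigma(E')<\infty$, which can hold only on a
$\mu_\sigma$-null set of $E$. So the continuous part of $\mu_\sigma$ is
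carried by $\mathcal B$. By spectral averaging \cite{CH}, the measure
$\int\varrho(\sigma)\mu_\sigma\,d\sigma$ is absolutely continuous
whenever $H_0$ is self-adjoint, $h$ is an orthogonal projection and
$f=hf$. Hence $\mu_\sigma$ is pure point almost surely. A countable
dense set of compactly supported $f$ completes the proof.
\hfill$\square$

\section{Counting eigenvalues at fixed energy}\label{appB}

We prove Proposition~\ref{prop:KR}. We use \eqref{eq:sigma} with $l=1$
and define
\[
\mathbf K_{E,s}[F]=\EE\sum_\sigma\varrho(\sigma)\,F(E,W_\sigma)\;.
\]
The expectation is over $W^\perp$. The sum runs, with multiplicity, over
those $\sigma$ for which $E$ is an eigenvalue of $H_\sigma+s\delta_0$.

\emph{Exchanging $\sigma$ and $E$.} We first show that
\begin{equation}\label{eq:exchange}
\EE\sum_n\|h\varphi_n\|^2F(E_n,W)=\int dE\;\mathbf K_{E,0}[F]\;.
\end{equation}
Fix $W^\perp$. Choose orthonormal bases of the eigenspaces as Borel
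functions of $(\sigma,E)$, by applying the Gram--Schmidt procedure to
the projections of a dense sequence. Treat each basis vector $\varphi$
separately. It satisfies $\|h\varphi\|>0$ by uniqueness for
\eqref{eq:schr}. For two points $(\sigma,E)$ and
$(\tilde\sigma,\tilde E)$ we have
\[
(E-\tilde E)\operatorname{Re}\langle\varphi,\tilde\varphi\rangle
=(\sigma-\tilde\sigma)\operatorname{Re}\langle\varphi,h\tilde\varphi\rangle\;.
\]
Let $\varepsilon>0$. Since $L^2$ is separable, the set of points
$(\sigma,E)$ splits into countably many Borel pieces on each of which
$\operatorname{Re}\langle\varphi,h\tilde\varphi\rangle/
\operatorname{Re}\langle\varphi,\tilde\varphi\rangle$ is a positive
constant up to a factor $1+\varepsilon$. Such a piece is the graph of a
bi-Lipschitz function. On it the measures $dE$ and
$\|h\varphi\|^2d\sigma$ agree up to a factor $(1+\varepsilon)^2$.
Summing over the pieces and letting $\varepsilon\to0$ gives
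\eqref{eq:exchange}.

\emph{Regular pairs.} Call $(E,W)$ regular if on both half-lines the
square integrable solutions have dimension $N$ and none of them, except
zero, vanishes at $0$. For regular pairs the data $(X_L,Y_L,X_R,Y_R)$
are defined as functions of $(E,W)$: take $X=\Phi'(0)\Phi(0)^{-1}$ and
$Y=\Phi(0)\Phi(0)^*$ for orthonormal bases $\Phi$.

For fixed $E$ the condition on the dimension holds for almost every
$W^\perp$ and all $\sigma$. By \eqref{eq:exchange} it holds almost
everywhere for the measure $\EE\sum_n\delta_{(E_n,W)}$. The points $x$
at which $\Phi(x)$ is singular are isolated, because $\Phi'(x)$ maps the
kernel of $\Phi(x)$ onto the orthogonal complement of its range. So all
but countably many shifts of such a pair are regular. The measure
$\EE\sum_n\delta_{(E_n,W)}$ is shift invariant, and by Fubini's theorem
it is carried by regular pairs. In particular $\varphi_n(0)\neq0$.

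\emph{Exchanging $\sigma$ and $s$.} Fix $E$. Let $F$ be a bounded
continuous function of $(X_L,Y_L,X_R,Y_R,W)$ which vanishes unless
$\sup_{[-1,1]}|W|\le C$ and the data lie in a fixed compact set with
$Y_L,Y_R>0$. On an interval of regular $\sigma$, Green's identity gives
\[
\partial_\sigma D=-\int h\,\Theta^*\Theta<0\;,
\]
where $\Theta=\Phi\,\Phi(0)^{-1}$ on either half-line. The ordered
eigenvalues $s_j(\sigma)$ of $D$ are therefore locally Lipschitz and
strictly decreasing. Where they are simple, their derivative is
$-\omega$ with $\omega=\|h\varphi\|^2/|\varphi(0)|^2$ for the
corresponding eigenfunction. They are almost surely simple, because $D$
has a density. For a test function $\chi$, a change of variables gives
\[
\int ds\,\chi(s)\,\mathbf K_{E,s}[F]=\EE\sum_j\chi(s_j)\,\omega_jF
=\int ds\,\chi(s)\,\mathbf R_{E,s}[\omega F]\;.
\]
The second equality is Proposition~\ref{prop:burke} together with the
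coarea formula, since a simple eigenvalue of $D$ has a gradient of norm
one.

Both $\mathbf R_{E,s}[\omega F]$ and $\mathbf K_{E,s}[F]$ are continuous
in $s$. For the first, translate $D$ by $s$ in \eqref{eq:R}. The
potential $W$ and $\omega$ depend continuously on the data, and $\omega$
is bounded on the support of $F$, so dominated convergence applies. For
the second, note that $\sigma$ is bounded on the support of $F$. By
continuous dependence in \eqref{eq:schr}, every $\sigma$ in this support
is the centre of an interval of regular values of a fixed deterministic
length. So a bounded number of maximal regular intervals meet the
support, and $F$ has compact support in each of them. Each interval
contributes at most $N$ terms $(\varrho F)(s_j^{-1}(s))$, which are
bounded and continuous in $s$.

We may therefore set $s=0$. This shows that
$\mathbf K_{E,0}=\omega\,\mathbf R_{E,0}$ on regular pairs, for every
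$E$. The measure $\mathbf R_{E,0}$ is carried by matrices $D$ with
one-dimensional kernel. By \eqref{eq:exchange}, all eigenvalues are thus
almost surely simple. Applying \eqref{eq:exchange} to $F/\omega$ proves
Proposition~\ref{prop:KR}. \hfill$\square$

\end{document}
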